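\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\operatorname{SL}_2}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Lagrange's equation with two arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove an asymptotic formula with a power saving for the number of solutions of $a^2+b^2+x^2+y^2=N$ when $a$ and $b$ carry arbitrary bounded weights. We deduce that the number of representations of a large $N\equiv4\pmod{24}$ by the squares of two primes and two almost primes has the expected order of magnitude.
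\end{abstract}
\maketitle

\section{Introduction}
By Lagrange's theorem, every positive integer $N$ can be written as
\begin{align}\label{lagrange}
N=a^2+b^2+x^2+y^2.
\end{align}
It is an old problem to count the solutions in primes or almost primes. For the equation
\begin{align}\label{twoprimes}
N=p_1^2+p_2^2+x^2+y^2
\end{align}
with $p_1,p_2$ prime, Greaves \cite{Greaves} found $\gg N(\log N)^{-5/2}$ solutions when $N\not\equiv0,1,5\pmod 8$ is large. Shields \cite{Shields} and Plaksin \cite{Plaksin} proved an asymptotic formula, with $x$ and $y$ unrestricted. For large $N\equiv4\pmod{24}$, Br\"udern and Fouvry \cite{BF} solved \eqref{lagrange} in integers with at most $34$ prime factors. Heath-Brown and Tolev \cite{HBT} solved it in one prime and three integers with at most $101$ prime factors, a number which Tsang and Zhao \cite{TZ} reduced to $5$. Heath-Brown and Tolev also raised the problem of making $x$ and $y$ almost prime in \eqref{twoprimes}.

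Very recently, Sun \cite{Sun} showed that such solutions exist, and a paper of Green and Peluse \cite{GP} shows that all four variables can be prime. (A related proof by Ding, Li, Liu, Sun and Zhao is reported in \cite{GP}.) The arguments of \cite{Sun} and \cite{GP} construct special solutions, in which $x^2+y^2$ has unusually many prime factors. They give neither an asymptotic formula nor a lower bound of the expected order.

We obtain the expected number of solutions in the problem of Heath-Brown and Tolev. The singular series for four squares of primes is
\begin{align*}
\mathfrak S(N)=\sum_{q\ge1}\ \sumstar_{s\bmod q}G^*(s/q)^4e(-sN/q),\qquad G^*(s/q)=\frac1{\varphi(q)}\sumstar_{u\bmod q}e(su^2/q).
\end{align*}

\begin{theorem}\label{thmPrimes}
There is an absolute constant $\vartheta>0$ with the following property. Let $N\equiv4\pmod{24}$ be large and $(\log N)^2\le z\le N^\vartheta$. The number of solutions of \eqref{twoprimes} in primes $p_1,p_2$ and positive integers $x,y$ with no prime factor below $z$ is
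\begin{align*}
\frac{\pi^2\mathfrak S(N)N}{4(\log N)^2}\prod_{p<z}\Big(1-\frac1p\Big)^2\Big(1+O\Big(e^{-\vartheta\log N/\log z}+\frac{\log\log N}{\log N}\Big)\Big).
\end{align*}
In particular, it is $\asymp\mathfrak S(N)N(\log N)^{-4}$ when $z$ is a sufficiently small fixed power of $N$.
\end{theorem}

To sieve $x$ and $y$ we need a power saving in \eqref{lagrange}, and we prove one for arbitrary weights on $a$ and $b$. For a function $\kappa$ on $(\ZZ/k\ZZ)^2$, put
\begin{align*}
G(s/q)&=\frac1{(kq)^2}\sum_{x,y\bmod kq}\kappa(x,y)\,e\Big(\frac{s(x^2+y^2)}q\Big),\\
A_q(m)&=\sumstar_{s\bmod q}G(s/q)e(-sm/q).
\end{align*}

\begin{theorem}\label{thmMain}
There are absolute constants $\delta,C>0$ such that, whenever $|\alpha_a|,|\beta_b|,|\kappa(x,y)|\le1$ and $1\le Z\le N^{1/4}$,
\begin{multline*}
\sum_{a^2+b^2+x^2+y^2=N}\alpha_a\beta_b\kappa(x,y)\\
=\pi\sum_{a^2+b^2<N}\alpha_a\beta_b\sum_{q\le Z}A_q(N-a^2-b^2)+O(k^CN^{1+\epsilon}Z^{-\delta}).
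\end{multline*}
Here $a,b$ run over the positive integers and $x,y$ over all integers.
\end{theorem}

The same method applies to cusp forms.

\begin{theorem}\label{thmCusp}
Let $f(z)=\sum_{m\ge1}\lambda(m)m^{(\ell-1)/2}e(mz)$ be a holomorphic cusp form of integral weight $\ell\ge1$ on some $\Gamma_1(M)$, and put $\lambda(0)=0$. There is $\delta=\delta(\ell)>0$ such that, for $|\alpha_a|,|\beta_b|\le1$ and $0<|h|\le N$,
\begin{align*}
\sum_{1\le a,b\le\sqrt N}\alpha_a\beta_b\,\lambda(|a^2+b^2+h|)\ll_fN^{1-\delta}.
\end{align*}
\end{theorem}

Several neighbouring problems have been studied. Blomer, Grimmelt, Li and Rydin Myerson \cite{BGLR} obtained the expected order of magnitude for $N=p+x^2+y^2$ with $x,y$ almost prime. Li \cite{Li} evaluated the sum of $\tau(p_1^2+p_2^2+1)$ with a logarithmic saving. Duke, Friedlander and Iwaniec \cite{DFI} obtained a power saving for the determinant equation with arbitrary weights on the two entries of one row. In that case the equation is linear in the remaining variables. Weighted counts on quadrics in four variables are also the subject of \cite{Kum} and \cite{GSS} (we have not been able to consult the text of the latter).

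We use the following notation. We write $X=\sqrt N$ and $e(x)=\exp(2\pi ix)$, and $\tau$ is the divisor function. A star restricts a sum to reduced residues, and $c_q(m)$ is the Ramanujan sum. The letters $\delta$ and $C$ denote small and large positive absolute constants, which may change from line to line, and implied constants may depend on $\epsilon$. A sequence $\beta$ is \emph{admissible} if it is supported on $[1,X]$ and bounded by $1$ in absolute value. For $X^{-1}\le\eta\le1$, an admissible sequence is \emph{$\eta$-flat} if its sum over every finite arithmetic progression is at most $\eta X$ in absolute value. Finally, $\hat\beta(x)=\sum_b\beta_be(bx)$.

\section{Outline of the proof}\label{Outline}
We may assume that $N$ is large and $k\le X$. For admissible $\alpha,\beta$, put
\begin{align*}
\BB_h(F)=\sum_{a,b}\alpha_a\beta_bF(h-a^2-b^2),\qquad \BB=\BB_N.
\end{align*}
If $F(m)=\int_0^1H(\xi)e(-m\xi)\,d\xi$, then the Cauchy--Schwarz inequality and Parseval's identity give
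\begin{align}\label{convex}
|\BB_h(F)|\le\|H\|_\infty\|\alpha\|_2\|\beta\|_2.
\end{align}
Let $r_\kappa(m)=\sum_{x^2+y^2=m}\kappa(x,y)$ and $F_0(m)=r_\kappa(m)e^{-2\pi m/N}$. The generating function of $F_0$ is $\Theta(\xi)=\sum_mF_0(m)e(m\xi)$.

\begin{lemma}\label{Poisson}
Let $(s,q)=1$. Then $|G(s/q)|\le2k^2/q$. If moreover $Y=N/(q^2(1+t^2))\ge1$, then
\begin{align*}
\Theta\Big(\frac sq+\frac tN\Big)=\frac{NG(s/q)}{2(1-it)}+O\Big(\frac{k^6X}Y\Big).
\end{align*}
\end{lemma}
\begin{proof}
For $\mathbf h\in\ZZ^2$, define $G_{\mathbf h}$ by inserting $e((h_1x+h_2y)/kq)$ in the definition of $G(s/q)$. Split $x,y$ into classes modulo $k$ and use the standard bound
\begin{align}\label{gauss}
\Big|\frac1q\sum_{x\bmod q}e\Big(\frac{ux^2+vx}q\Big)\Big|^2\le\frac{(2u,q)}q.
\end{align}
This gives $|G_{\mathbf h}|\le2k^2/q$. By Poisson summation modulo $kq$,
\begin{align*}
\Theta\Big(\frac sq+\frac tN\Big)=\frac N{2(1-it)}\sum_{\mathbf h}G_{\mathbf h}\,e\Big(-\frac{N|\mathbf h|^2}{4k^2q^2(t+i)}\Big).
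\end{align*}
A term with $\mathbf h\ne0$ contributes at most $k^2XY^{1/2}\exp(-\pi|\mathbf h|^2Y/2k^2)$, and the lemma follows.
\end{proof}

We use the matrices
\begin{align*}
\nn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\sigma(y)=\begin{pmatrix}0&-1/y\\y&0\end{pmatrix},\quad
g_Y(\xi)=\nn(\xi)\begin{pmatrix}Y^{-1/2}&0\\0&Y^{1/2}\end{pmatrix}.
\end{align*}
They satisfy $g_Y(\xi)\nn(t)=g_Y(\xi+t/Y)$. For a matrix of determinant $1$ with $c\ne0$, we have
\begin{align}\label{bruhat}
\begin{pmatrix}a&*\\c&d\end{pmatrix}=\nn(a/c)\,\sigma(c)\,\nn(d/c).
\end{align}
The height $\hgt(g)$ of $g\in\SL(\RR)$ is the maximum of $|(c,d)g|^{-2}$ over nonzero $(c,d)\in\ZZ^2$. Up to sign, at most one primitive vector gives a value above $1$. For $g=g_N(s/q+t/N)$, the vector $(q,-s)$ gives the number $Y$ of Lemma \ref{Poisson}.

Fix a smooth decreasing function $\varrho$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $2\le R\le X^{1/2}$, put
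\begin{align*}
V_q(y)&=\int_\RR\Big(1-\varrho\Big(\frac N{Rq^2(1+t^2)}\Big)\Big)\frac{e(-yt)}{2(1-it)}\,dt,\\
F_1(m)&=\sum_{q\le X/\sqrt R}A_q(m)V_q(m/N),\\
F_2(m)&=\int_0^1\Theta(\xi)\,\varrho\big(\hgt(g_N(\xi))/R\big)\,e(-m\xi)\,d\xi.
\end{align*}
Lemma \ref{Poisson} and \eqref{convex} give
\begin{align}\label{split}
\BB(F_0)=M_1+M_2+O(k^6N/R),\qquad M_1=\BB(F_1),\quad M_2=\BB(F_2).
\end{align}

The main term comes from $M_1$, which is evaluated in Section \ref{EvalM1}. Its moduli are smaller than $X$, so a mean square estimate of Barban--Davenport--Halberstam type applies. This is how Plaksin \cite{Plaksin} and Li \cite{Li} treat small moduli when the weights are supported on primes.

For $M_2$, the bound \eqref{convex} just fails to save anything. In Section \ref{EvalM2} we remove $\alpha$ by the Cauchy--Schwarz inequality, but retain the information that $a^2$ is a square by means of the square sieve \cite{HB}. This saves a power in the diagonal terms. The off-diagonal terms are Fourier coefficients of an automorphic function at the frequencies $b'^2-b^2$. They are bounded by Lemma \ref{Key}, whose proof occupies Section \ref{KeyProof}. There the factorization of $b'^2-b^2$ lets us pass from $\beta$ to $\hat\beta$, and the cancellation comes from the mixing of the horocycle flow. The theorems are deduced in Section \ref{Proofs}.

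\section{Preliminaries}\label{Prelim}
\begin{lemma}\label{BDH}
If $\beta$ is $\eta$-flat and $1\le Q\le X$, then
\begin{align*}
\sum_{q\le Q}\frac1q\sum_{s\bmod q}\Big|\sum_b\beta_be(sb^2/q)\Big|^2\ll X^{2+\epsilon}\big(\eta^{1/2}+Q/X\big)^{1/2}.
\end{align*}
\end{lemma}
\begin{proof}
Let $\Delta=\max(\eta^{1/2},Q/X)$, and let $\beta(q,u)$ be the sum of $\beta_b$ over $b\equiv u\pmod q$. Then
\begin{align*}
\sum_{q\le Q}\sum_{u\bmod q}|\beta(q,u)|^2\ll\log X\sum_{r\le Q}\frac1r\sumstar_{s\bmod r}|\hat\beta(s/r)|^2\ll X^{2+\epsilon}\Delta.
\end{align*}
Here we used $|\hat\beta(s/r)|\le r\eta X$ for $r\le\eta^{-1/2}$, and the large sieve \cite[Chapter 7]{IK} on dyadic ranges of larger $r$.

Let $l=l(q,u)$ be the largest integer with $l\mid u$ and $l^2\mid q$. The congruence $v^2\equiv u^2\pmod q$ has $O(lq^\epsilon)$ solutions $v$. Hence the sum in the lemma is $\ll X^\epsilon\sum_{q,u}l(q,u)|\beta(q,u)|^2$. The terms with $l\le\Delta^{-1/2}$ are acceptable by the last display. The others sum to at most
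\begin{align*}
\sum_{l>\Delta^{-1/2}}\ \sum_{q\le Q,\ l^2\mid q}l\cdot\frac ql\Big(\frac{2X}q\Big)^2\ll X^{2+\epsilon}\Delta^{1/2}.
\end{align*}
\end{proof}

The next lemma is a dual function argument of the kind used in \cite{PP}.

\begin{lemma}\label{Dual}
Let $X^{-1}\le\eta_0\le1$ and $0<\theta\le1$. Suppose that $|F(h-a^2-b^2)|\le K$ for $1\le a,b\le X$, and that
\begin{enumerate}
\item[(i)] $|\BB_h(F)|\le KX^2\eta^\theta$ if $\alpha$ or $\beta$ is $\eta$-flat with $\eta\ge\eta_0$;
\item[(ii)] $|\BB_h(F)|\le KX^2\eta_0$ if $\alpha,\beta$ are indicators of progressions.
\end{enumerate}
Then $|\BB_h(F)|\le KX^2\eta_0^{\theta^2/4}$ for all admissible $\alpha,\beta$.
\end{lemma}
\begin{proof}
First let $\beta$ be the indicator of a progression. Let $\alpha^*_a$ be the complex conjugate of $(KX)^{-1}\sum_b\beta_bF(h-a^2-b^2)$, for $1\le a\le X$. By (ii), $\alpha^*$ is $\eta_0$-flat, so (i) applied to $\alpha^*,\beta$ gives $\sum|\alpha_a^*|^2\le X\eta_0^\theta$. Therefore $|\BB_h(F)|\le KX^2\eta_0^{\theta/2}$ for this $\beta$ and every admissible $\alpha$.

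Now fix $\alpha$ and define $\beta^*$ from it in the same way. We have just shown that $\beta^*$ is $\eta_0^{\theta/2}$-flat. Repeating the argument proves the lemma.
\end{proof}

For a smooth function $\Psi$ on $\SL(\RR)$, let $\|\Psi\|_{(j)}$ be the sum of the sup norms of its derivatives of order at most $j$ along a fixed basis of left invariant vector fields. We use the same notation for functions on $\RR$. Right translation by $g$ increases this norm by a factor $O_j(\|g\|^{2j})$. The function $\varrho(\hgt(g)/R)$ has bounded norms, uniformly for $R\ge2$.

For $P\ge2$, we say that $\phi$ has \emph{complexity} $P$ if it is left invariant under $\Gamma_1(M)$ for some $M\ll P^{O(1)}$, is supported on $\hgt(g)\ll P^{O(1)}$, and satisfies $\|\phi\|_{(j)}\ll_jP^{O_j(1)}$ for all $j$. The exponents here will always be absolute. We put
\begin{align*}
\widetilde\phi(m)=\int_0^1\phi(g_N(\xi))e(-m\xi)\,d\xi.
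\end{align*}

\begin{lemma}\label{Theta}
Let $\kappa$ be a function on $(\ZZ/k\ZZ)^2$ with $|\kappa|\le1$, and let $w$ be a Schwartz function on $\RR^2$. There is a smooth function $\Theta_{\kappa,w}$ on $\Gamma_1(4k^2)\backslash\SL(\RR)$ with
\begin{align*}
\Theta_{\kappa,w}(g_N(\xi))=\frac1X\sum_{\mathbf x\in\ZZ^2}\kappa(\mathbf x)w(\mathbf x/X)e(\xi|\mathbf x|^2).
\end{align*}
This function and each of its derivatives are bounded at $g$ by $(k\hgt(g))^{O(1)}$ times a Schwartz seminorm of $w$.
\end{lemma}
\begin{proof}
Take $\sum_{\mathbf x}\kappa(\mathbf x)(\omega(g)w)(\mathbf x)$, where $\omega$ is the Weil representation of the form $|\mathbf x|^2$; see \cite[\S1]{Shintani}. The series attached to the cosets in $(2k)^{-1}\ZZ^2/k\ZZ^2$ transform under $\SL(\ZZ)$ by a unitary representation which is trivial on $\Gamma(4k^2)$. Our sum is also invariant under $\nn(1)$. The transformation law reduces the bounds to $g$ in a Siegel set, where they follow by estimating each term. Differentiation in $g$ applies to $w$ a differential operator with polynomial coefficients.
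\end{proof}

\begin{lemma}\label{Mixing}
Let $\Psi,\Psi'$ be smooth functions on $\Gamma(M)\backslash\SL(\RR)$, and integrate with respect to the invariant probability measure. For $g'\in\SL(\RR)$, $Y\ge1$ and $h\in\ZZ$,
\begin{align}
\int\Psi(gg')\Psi'(g)\,dg&=\int\Psi\int\Psi'+O\big(\|g'\|^{-\delta}\|\Psi\|_{(C)}\|\Psi'\|_{(C)}\big),\label{mix}\\
\frac1M\int_0^M\Psi(g_Y(\xi))e(-h\xi)\,d\xi&=\one_{h=0}\int\Psi+O\big(M^CY^{-\delta}\|\Psi\|_{(C)}\big).\label{horo}
\end{align}
\end{lemma}
\begin{proof}
The estimate \eqref{mix}, uniformly in $M$, follows from Selberg's bound $\lambda_1\ge3/16$ \cite{Selberg} and the bounds for matrix coefficients in \cite{CHH}; see \cite[\S9]{Venkatesh}. We recall the standard deduction of \eqref{horo}, to show the dependence on $M$.

Let $\rho\ge0$ be a bump function of small radius $\Delta$ about $(0,1)$. Put $\Psi'(g)=\sum\rho((c,d)g)$, summed over primitive $(c,d)\equiv(0,1)\pmod M$. At most one term is nonzero, so $\|\Psi'\|_{(j)}\ll\Delta^{-j}$, while $\int\Psi'\gg\Delta^2M^{-2}$. Take $g'=g_Y(0)$ in \eqref{mix}, divide by $\int\Psi'$ and unfold. The left side becomes an average of $M^{-1}\int_0^M\Psi(\nn(\xi)pg')\,d\xi$ over lower triangular matrices $p=I+O(\Delta)$. Since also $g'^{-1}pg'=I+O(\Delta)$, the case $h=0$ follows on taking $\Delta$ to be a small power of $1/Y$.

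For $h\ne0$ we argue as in \cite[\S3]{Venkatesh}. We may assume that $\int\Psi=0$. Shift $\xi$ by $t/Y$, average over $0\le t\le L$, and apply the Cauchy--Schwarz inequality. By the case $h=0$ and \eqref{mix}, the square of the integral is $\ll(L^{-\delta}+(ML)^CY^{-\delta})\|\Psi\|_{(C)}^2$. Take $L$ to be a small power of $Y$.
\end{proof}

\section{Evaluation of $M_1$}\label{EvalM1}
Put $Q=X/\sqrt R$, so that $Q\ge X^{3/4}$. Write $q=q_1q_2$ with $q_1\mid(2k)^\infty$ and $(q_2,2k)=1$. By the Chinese remainder theorem,
\begin{align*}
A_q(m)=A_{q_1}(m)\Big(\frac{-1}{q_2}\Big)\frac{c_{q_2}(m)}{q_2}.
\end{align*}
Lemma \ref{Poisson} gives $|A_{q_1}(m)|\le2k^2$, and there are $O(X^\epsilon)$ choices of $q_1\le X$. Hence
\begin{align}\label{Aq}
\sum_{q\le X}|A_q(m)|\ll k^2X^\epsilon\qquad(0<|m|\le N).
\end{align}
The $O(X^\epsilon)$ pairs with $a^2+b^2=N$ contribute $O(k^2X^{1+\epsilon})$ to each sum in this section, and we omit or restore them as convenient.

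\begin{lemma}\label{LargeModuli}
If $|w_q|\le1$ and $F=\sum_{Z<q\le Q}w_qA_q$, then
\begin{align*}
\BB(F)\ll k^2X^{2+\epsilon}(Z^{-\delta}+R^{-\delta}).
\end{align*}
\end{lemma}
\begin{proof}
We apply Lemma \ref{Dual} with $K\asymp k^2X^\epsilon$ and $\eta_0=\max(Z^{-1/6},Q/X)$. The pointwise bound is \eqref{Aq}. We have
\begin{align*}
|\BB(F)|\le\sum_{q\le Q}\frac{2k^2}q\sum_{s\bmod q}\Big|\sum_a\alpha_ae(sa^2/q)\Big|\,\Big|\sum_b\beta_be(sb^2/q)\Big|.
\end{align*}
Every admissible sequence is $1$-flat, so the Cauchy--Schwarz inequality and Lemma \ref{BDH} give (i) with $\theta=1/8$.

For (ii), let the progressions have first terms $a_0,b_0$ and differences $j,j'$. By \eqref{Aq} we may assume that $j,j'\le Z^{1/6}$. For each $q$, cut both progressions into blocks of $q$ consecutive terms. What is left over lies among the last $Q$ terms, and contributes $O(k^2QX^{1+\epsilon})$ in total by \eqref{Aq}. The mean of $A_q(N-a^2-b^2)$ over a pair of blocks is
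\begin{align*}
\sumstar_{s\bmod q}G(s/q)\,\frac1{q^2}\sum_{u,v\bmod q}e\Big(\frac{s((a_0+ju)^2+(b_0+j'v)^2-N)}q\Big).
\end{align*}
Factor this according to $q=q_1q_2$, where now $q_1\mid(2kjj')^\infty$ and $(q_2,2kjj')=1$. The first factor is $O(k^2jj'/q_1)$ by \eqref{gauss}, and the second is $c_{q_2}(N)/q_2^2$. Condition (ii) follows, since
\begin{align*}
jj'\sum_{q_1q_2>Z}\frac{(N,q_2)}{q_1q_2^2}\le Z^{-1/6}\sum_{q_1,q_2}\frac{(N,q_2)}{q_1^{1/2}q_2^{3/2}}\ll X^\epsilon Z^{-1/6}.
\end{align*}
\end{proof}

In the terms of $M_1$ with $q>Z$, take the integral over $t$ outside. It is supported on $|t|\le X$, and the factors $e(ta^2/N)$ and $e(tb^2/N)$ can be absorbed in $\alpha$ and $\beta$. Thus Lemma \ref{LargeModuli} bounds these terms, with the loss of a factor $\log X$.

For $y\ne0$ we have
\begin{align*}
\pi e^{-2\pi y}\one_{y>0}-V_q(y)=\int_\RR\varrho\Big(\frac{Q^2}{q^2(1+t^2)}\Big)\frac{e(-yt)}{2(1-it)}\,dt.
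\end{align*}
For $q\le Z$ this is $O(q/(Q|y|))$, by partial integration. Each integer $m$ has $O(X^\epsilon)$ representations as $N-a^2-b^2$. So by \eqref{Aq}, replacing $V_q(y)$ by $\pi e^{-2\pi y}\one_{y>0}$ for all $q\le Z$ costs $O(k^2X^{2+\epsilon}Z/Q)=O(k^2X^{7/4+\epsilon})$. We conclude that
\begin{align}\label{M1}
M_1=\BB(F^\sharp)+O\big(k^2X^{2+\epsilon}(Z^{-\delta}+R^{-\delta})\big),
\end{align}
where $F^\sharp(m)=\pi e^{-2\pi m/N}\one_{m>0}\sum_{q\le Z}A_q(m)$.

\section{Estimation of $M_2$}\label{EvalM2}
We have $F_2=X\widetilde\phi$, where $\phi(g)=\Theta_{\kappa,w}(g)\varrho(\hgt(g)/R)$ and $w(\mathbf x)=e^{-2\pi|\mathbf x|^2}$. By Lemma \ref{Theta}, $\phi$ has complexity $kR$. This is all that we shall use about it. The main input is the following lemma, which is proved in Section \ref{KeyProof}.

\begin{lemma}\label{Key}
If $\Phi$ has complexity $P$, $\beta$ is $\eta$-flat and $\beta'$ is admissible, then
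\begin{align*}
\sum_{b\ne b'}\beta_b\beta'_{b'}\widetilde\Phi(b'^2-b^2)\ll P^CX^{1+\epsilon}\eta^\delta.
\end{align*}
\end{lemma}

\begin{lemma}\label{Minor}
Let $\phi$ have complexity $P$, let $F=X\widetilde\phi$, and let $0<|h|\le N$.
\begin{enumerate}
\item[(i)] If $\alpha$ or $\beta$ is $\eta$-flat, then $\BB_h(F)\ll P^CX^{2+\epsilon}\eta^\delta$.
\item[(ii)] If $\alpha,\beta$ are indicators of progressions, then $\BB_h(F)\ll P^CX^{2-\delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By symmetry, suppose that $\beta$ is $\eta$-flat. Let $(\log X)^2\le L\le X^{1/3}$, let $\mathcal P$ be the set of primes in $(L,2L]$, and put
\begin{align*}
\nu(n)=\Big(\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\Big(\frac np\Big)\Big)^2.
\end{align*}
Then $\nu(a^2)\gg1$ for $1\le a\le X$, so
\begin{align}\label{sieved}
|\BB_h(F)|^2\ll X\sum_{n\in\ZZ}\nu(n)\Big|\sum_b\beta_bF(h-n-b^2)\Big|^2=X(D_1+D_2).
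\end{align}
Here $D_1$ collects the terms $b=b'$ in the expanded square, and $D_2$ the others.

We have $D_1\le\sum_m|F(m)|^2\sum_{b\le X}\nu(h-m-b^2)$. If $p\nmid n$, the sum of $(\frac{n-b^2}p)$ over $b\bmod p$ is $\pm1$. For $0<|n|\le N^2$, only $O(\log X)$ primes divide $n$, and therefore
\begin{align*}
\sum_{b\le X}\nu(n-b^2)\ll\frac{X\log X}{|\mathcal P|}+\frac X{L^2}+L^2\ll\frac{X^{1+\epsilon}}L.
\end{align*}
Parseval's identity gives $\sum_m(1+m^2/N^2)|F(m)|^2\ll P^CX^2$. Since $h\ne0$, \eqref{horo} gives $F(h)\ll P^CX^{1-\delta}$. Using $\nu\le1$ when $m=h$ or $|m-h|>N^2$, we obtain
\begin{align*}
D_1\ll P^CX^{3+\epsilon}(L^{-1}+X^{-\delta}).
\end{align*}

In $D_2$, expand $\nu(n)$ in additive characters $e(sn/q)$ with $q\le4L^2$. The absolute values of the coefficients have sum $O(L^2)$. Put $\Phi(g)=\phi(g)\overline{\phi(\nn(s/q)g)}$. If $\phi$ is invariant under $\Gamma_1(M)$, then $\Phi$ is invariant under $\Gamma_1(Mq^2)$, so $\Phi$ has complexity $PL$. Multiplying Fourier series gives
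\begin{multline*}
\sum_ne(sn/q)F(h-n-b^2)\overline{F(h-n-b'^2)}\\
=X^2e\big(s(h-b'^2)/q\big)\,\widetilde\Phi(b'^2-b^2).
\end{multline*}
Lemma \ref{Key} now shows that $D_2\ll(PL)^CX^{3+\epsilon}\eta^\delta$. Insert both bounds in \eqref{sieved}, and take $L$ to be $(\log X)^2$ times a small power of $1/\eta$.

(ii) Let $2\le J\le X$. By \eqref{convex}, with an error $O(P^CX^2J^{-1/2})$ we may assume that both differences are at most $J$. With the same error, we may replace the indicators of the two underlying intervals by smooth minorants $w_1(a/X)$ and $w_2(b/X)$, where $\|w_i\|_{(j)}\ll J^j$. By Lemma \ref{Theta}, the sum then equals $X^2\widetilde\Psi(h)$, where $\Psi=\phi\,\Theta_{\kappa',w_1\otimes w_2}$ and $\kappa'$ detects the two residue classes. As $\Psi$ has complexity $PJ$, \eqref{horo} bounds this by $(PJ)^CX^{2-\delta}$. Take $J$ to be a small power of $X$.
\end{proof}

\section{Proof of Lemma \ref{Key}}\label{KeyProof}
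Throughout this section $\beta$ is $\eta$-flat, $\beta'$ is admissible and $P\ge2$.

\subsection{A sum over the modular group}
\begin{lemma}\label{ModularSum}
Let $\Lambda\le P$ be a positive integer, and let $\theta_1,\theta_2\in\Lambda^{-1}\ZZ$ satisfy $0<|\theta_i|\le P$. Let $\psi$ be a function on $\SL(\ZZ/\Lambda\ZZ)$ with $|\psi|\le1$, and let $W$ be smooth and supported in $[1/P,P]$. Then, with $\gamma=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)\in\SL(\ZZ)$,
\begin{multline*}
\sum_cW\Big(\frac cX\Big)\sum_{\substack{a,d\bmod\Lambda c\\ad\equiv1\bmod c}}\psi(\gamma)\,\hat\beta\Big(\frac{\theta_2a-\theta_1d}c\Big)\hat\beta'\Big(\frac{\theta_2a+\theta_1d}c\Big)\\
\ll P^C\|W\|_{(C)}X^{3+\epsilon}\eta^\delta.
\end{multline*}
\end{lemma}
\begin{proof}
Only boundedly many derivatives of $W$ will be used, and we may assume that they are bounded by $1$.

\emph{Step 1: an automorphic kernel.} Fix an even smooth $w\ge0$, supported in $[-\frac1{10},\frac1{10}]$, with integral $1$. Its Fourier transform satisfies $\hat w\ge1/2$ on $[0,1]$. Put $f_1(x)=\sum_b\beta_b\hat w(b/X)^{-1}e(bx)$, and define $f_2$ from $\beta'$ likewise. Then $\|f_i\|_2^2\ll X$ and
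\begin{align*}
\hat\beta(x_0)=X\int_\RR f_1(x)w(X(x-x_0))\,dx.
\end{align*}
We use two systems of coordinates on the plane, related by
\begin{align*}
x=\theta_2\zeta+\theta_1\xi,\qquad y=\theta_2\zeta-\theta_1\xi.
\end{align*}
Let $(x_\gamma,y_\gamma)$ be the point with $(\xi,\zeta)=(-d/c,a/c)$, and put
\begin{align*}
K(x,y)=\sum_{\gamma\in\SL(\ZZ),\ c>0}\psi(\gamma)W(c/X)\,w(X(x-x_\gamma))\,w(X(y-y_\gamma)).
\end{align*}
This function has period $\Lambda$ in $\xi$ and in $\zeta$, and so is also periodic in $x$ and in $y$. Let $\EE$ denote the mean value of a periodic function. By unfolding, the sum in the lemma is $2|\theta_1\theta_2|\Lambda^2X^2\,\EE\,Kf_1(x)f_2(y)$. It therefore suffices to prove that
\begin{align}\label{goal}
\EE\,Kf_1(x)f_2(y)\ll P^CX^{1+\epsilon}\eta^\delta.
\end{align}
For any periodic kernel $K$, two applications of the Cauchy--Schwarz inequality give
\begin{align}\label{box}
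|\EE\,Kf_1(x)f_2(y)|\le\|K\|_\square\|f_1\|_2\|f_2\|_2,
\end{align}
where $\|K\|_\square^4=\EE\,K(x,y)\overline{K(x',y)}\,\overline{K(x,y')}K(x',y')$.

By \eqref{bruhat},
\begin{align*}
g_X(\zeta)^{-1}\gamma\,g_X(\xi)=\nn\big(X(a/c-\zeta)\big)\,\sigma(c/X)\,\nn\big(X(\xi+d/c)\big).
\end{align*}
Define $k_0(\nn(-s)\sigma(v)\nn(t))=W(v)w(\theta_2s+\theta_1t)w(\theta_2s-\theta_1t)$ for $v>0$, and $k_0=0$ elsewhere. Then $K=\KK(g_X(\xi),g_X(\zeta))$, where
\begin{align*}
\KK(g,g')=\sum_{\gamma\in\SL(\ZZ)}\psi(\gamma)k_0(g'^{-1}\gamma g)
\end{align*}
is invariant under $\Gamma(\Lambda)$ in each variable. The function $k_0$ is smooth and supported on matrices of norm $P^{O(1)}$. So $\KK$ vanishes unless $\hgt(g')\ge\hgt(g)/B$, for some $B=P^{O(1)}\ge1$. Moreover, if $\gamma_0$ and $\gamma$ both contribute, then $g^{-1}\gamma_0^{-1}\gamma g$ has norm $P^{O(1)}$. Taking $g$ in a Siegel set, we see that there are $O(P^C\hgt(g))$ such $\gamma$. Hence $\KK$ and its derivatives of bounded order are $O(P^C\hgt(g))$.

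Let $Y\ge2B$, and write $K=K_0+K_1$ with $K_0=K\varrho(\hgt(g_X(\xi))/Y)$.

\emph{Step 2: the cusps.} Let $\MM_T$ be the set of $\xi$ with $\hgt(g_X(\xi))\ge T$. It is empty for $T>X$. We have
\begin{align}\label{dyadic}
|K_1|\ll P^C\sum_TT\,\one_{\MM_T}(\xi)\one_{\MM_T}(\zeta),
\end{align}
where $T$ runs through the numbers $2^iY/B\le X$ with $i\ge0$. If $\xi\in\MM_T$, then $|c\xi+d|\le\Delta=(XT)^{-1/2}$ for some $d$ and some $1\le c\le(X/T)^{1/2}$. Choose a Schwartz function $w_0\ge\one_{[-1,1]}$ with $\hat w_0$ supported in $[-1,1]$. Then $\one_{\MM_T}(\xi)$ is at most
\begin{align*}
\sum_{c\le(X/T)^{1/2}}\sum_{d\in\ZZ}w_0\Big(\frac{c\xi+d}\Delta\Big)
=\Delta\sum_{c\le(X/T)^{1/2}}\sum_{j\in\ZZ}\hat w_0(\Delta j)e(jc\xi)
=\sum_{|n|\le X}\mu_ne(n\xi),
\end{align*}
where $\mu_0\ll1/T$ and $\mu_n\ll\Delta\tau(|n|)$ for $n\ne0$.

Consider the four points in the definition of $\|\cdot\|_\square$. Their $\xi$-coordinates have alternating sum zero. Three of these, together with one $\zeta$-coordinate, are independent linear forms in $x,x',y,y'$. Therefore
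\begin{align*}
\|T\,\one_{\MM_T}(\xi)\one_{\MM_T}(\zeta)\|_\square^4\le T^4\mu_0\sum_n|\mu_n|^4\ll\frac1T+\frac{TX^\epsilon}X.
\end{align*}
By \eqref{box}, applied to $|f_1|$ and $|f_2|$, the terms of \eqref{dyadic} with $T\le X/Y$ contribute $O(P^CX^{1+\epsilon}Y^{-1/4})$ to \eqref{goal}.

Suppose that $T>X/Y$ and $\xi,\zeta\in\MM_T$. Then $x$ is within $(PY)^C/X$ of a rational number with denominator at most $PY$. Flatness and partial summation give $f_1(x)\ll(PY)^C\eta X$. Since $f_2\ll X$ and $\MM_T$ has density $O(1/T)$, these terms contribute $O((PY)^C\eta X)$.

\emph{Step 3: the remaining part.} The kernel $K_0$ comes from a function $\KK_0$ on $(\Gamma(\Lambda)\backslash\SL(\RR))^2$ whose derivatives of bounded order are $O((PY)^C)$. As $\EE f_1(x)f_2(y)=0$, we may subtract a constant and assume that $\int\KK_0=0$. Fixing $x',y'$ in the definition of $\|\cdot\|_\square$, we find periodic functions $h_1,h_2$, bounded by $1$, with
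\begin{align*}
\|K_0\|_\square^4\ll(PY)^C\,|\EE\,K_0h_1(x)h_2(y)|.
\end{align*}
The shifts $x\mapsto x+s/X$ and $y\mapsto y+t/X$ act on $\KK_0$ as the right translations $U_s$ and $V_t$ by
\begin{align*}
\Big(\nn\Big(\frac s{2\theta_1}\Big),\nn\Big(\frac s{2\theta_2}\Big)\Big)\qquad\text{and}\qquad\Big(\nn\Big(\frac{-t}{2\theta_1}\Big),\nn\Big(\frac t{2\theta_2}\Big)\Big).
\end{align*}
Make these shifts and average over $s\in[0,S]$ and $t\in[0,S']$, where $S,S'\ge1$. Apply the argument of \eqref{box} in the variables $s,t$, and then H\"older's inequality in $x,y$. This bounds $|\EE\,K_0h_1h_2|^4$ by the average over $s,s'\in[0,S]$ and $t,t'\in[0,S']$ of
\begin{align}\label{fourfold}
\EE\,\big(V_t\Psi\cdot\overline{V_{t'}\Psi}\big)(g_X(\xi),g_X(\zeta)),\qquad \Psi=U_s\KK_0\cdot\overline{U_{s'}\KK_0}.
\end{align}

We apply Lemma \ref{Mixing} to one factor of the product space at a time. By \eqref{horo}, the mean \eqref{fourfold} equals $\int V_t\Psi\,\overline{V_{t'}\Psi}+O((PYSS')^CX^{-\delta})$. Both $U_s$ and $V_t$ move each factor with speed at least $1/(2P)$. So \eqref{mix} gives
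\begin{align*}
\int V_t\Psi\,\overline{V_{t'}\Psi}&=\Big|\int\Psi\Big|^2+O\big((PYS)^C(1+|t-t'|)^{-\delta}\big),\\
\int\Psi&\ll(PY)^C(1+|s-s'|)^{-\delta}.
\end{align*}
It follows that
\begin{align*}
|\EE\,K_0h_1h_2|^4\ll(PY)^C\big(S^{-\delta}+S^CS'^{-\delta}+(SS')^CX^{-\delta}\big).
\end{align*}
Take $S'$ to be a small power of $X$, and $S$ a small power of $S'$. Then $\|K_0\|_\square\ll(PY)^CX^{-\delta}$.

Altogether, the left side of \eqref{goal} is
\begin{align*}
\ll X^{1+\epsilon}\big(P^CY^{-1/4}+(PY)^C(\eta+X^{-\delta})\big).
\end{align*}
Since $\eta\ge1/X$, we obtain \eqref{goal} by taking $Y$ to be $2B$ times a small power of $1/\eta$.
\end{proof}

\subsection{Sums of Kloosterman sums}
Let $M\mid c$, $(r,M)=1$ and $h\ne0$. Detecting the condition $(a,c)=1$ by the M\"obius function, we see that the inner sum below is at most the sum of the common divisors of $h$ and $c/M$. Hence
\begin{align}\label{ramanujan}
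\sum_{c\le2Q,\ M\mid c}\ \Big|\sumstar_{\substack{a\bmod c\\a\equiv r\bmod M}}e(ha/c)\Big|\le2Q\tau(|h|).
\end{align}
Given $M$, an integer $m$ and a smooth function $W$ supported in $[1,2]$, put
\begin{align*}
T_{Q,r}(h)=\sum_{M\mid c}W\Big(\frac cQ\Big)\sumstar_{\substack{a\bmod c\\a\equiv r\bmod M}}e\Big(\frac{ma-h\bar a}c\Big).
\end{align*}

\begin{lemma}\label{Kloosterman}
If $M\le P$, $1\le|m|\le P$ and $X\le Q\le PX$, then
\begin{align*}
\sum_{b\ne b'}\beta_b\beta'_{b'}T_{Q,1}(b^2-b'^2)\ll P^C\|W\|_{(C)}X^{3+\epsilon}\eta^\delta.
\end{align*}
\end{lemma}
\begin{proof}
Normalize $W$ as before. For $Q'\ge1/2$ and $(r,M)=1$, \eqref{ramanujan} and the dual form of the large sieve give
\begin{align}\label{Ttrivial}
T_{Q',r}(0)\ll PQ',\qquad\sum_{|h|\le Q'^2}|T_{Q',r}(h)|^2\ll Q'^4.
\end{align}
By the first bound we may include the terms $b=b'$. Put $u=b-b'$ and $v=b+b'$.

We separate $u$ and $v$ by a variant of Selberg's identity for Kloosterman sums. Let
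\begin{align*}
T^*_{Q,r}(u,v)=\sum_{M\mid c}W\Big(\frac cQ\Big)\sum_{\substack{a,d\bmod c,\ ad\equiv v\bmod c\\a\equiv r\bmod M}}e\Big(\frac{ma-ud}c\Big).
\end{align*}
First sort the terms by $j=(a,c)$, which divides $v$ and is coprime to $M$. Then $d$ is determined modulo $c/j$, and the sum over $d$ vanishes unless $j\mid u$. This gives the first of the following identities, and the second follows by M\"obius inversion:
\begin{align}
T^*_{Q,r}(u,v)&=\sum_{j\mid(u,v),\ (j,M)=1}j\,T_{Q/j,\,r\bar j}(uv/j^2),\label{sel1}\\
T_{Q,1}(uv)&=\sum_{j\mid(u,v),\ (j,M)=1}\mu(j)j\,T^*_{Q/j,\,\bar j}(u/j,v/j).\label{sel2}
\end{align}
Let $J\ge1$. In the terms of \eqref{sel2} with $j>J$, substitute \eqref{sel1} and sum over $u,v$ in absolute value. By \eqref{Ttrivial}, the divisor bound and the Cauchy--Schwarz inequality, these terms contribute
\begin{align}\label{tail}
\ll PX^\epsilon\sum_{J<n\le2X}\tau(n)\,n\,(Q/n)^3\ll P^4X^{3+\epsilon}/J.
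\end{align}

For $j\le J$, sort the terms of $T^*_{Q/j,\bar j}(u/j,v/j)$ by $l=(d,c)$ instead, and write $lc,ld$ in place of $c,d$. Then $jl\mid v$. If $a$ now denotes any inverse of $d$ modulo $c$, the old variable $a$ runs through $va/(jl)+ic$ with $i\bmod l$. Thus
\begin{align*}
T^*_{Q/j,\bar j}\Big(\frac uj,\frac vj\Big)=\sum_{l\mid v/j}\ \sum_{c:\,M\mid lc}W\Big(\frac{jlc}Q\Big)\sumstar_{d\bmod c}\psi_l(a,c)\,e\Big(\frac{mva}{jl^2c}-\frac{ud}{jc}\Big),
\end{align*}
where $\psi_l(a,c)$ is the sum of $e(mi/l)$ over those $i\bmod l$ with $va/(jl)+ic\equiv\bar j\pmod M$. Replacing $i$ by $i+M$ shows that $\psi_l=0$ unless $l\mid mM$. Since $m\ne0$, we may assume that $l\le P^2$.

Fix $j,l$ and the classes of $b,b'$ modulo $jlM$. This decides the conditions $j\mid u$ and $jl\mid v$, and the restriction of $\beta$ to its class is still $\eta$-flat. The factor $\one_{M\mid lc}\psi_l(a,c)$ is bounded by $l$ and now depends only on $a,c$ modulo $M$. Put
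\begin{align*}
\Lambda=jl^2M,\qquad\theta_1=1/j,\qquad\theta_2=m/(jl^2),
\end{align*}
and average over the lifts of $a,d$ modulo $\Lambda c$. After summing over $b,b'$, we have a sum of the form treated in Lemma \ref{ModularSum}, with $(PJ)^{O(1)}$ in place of $P$. The terms $j\le J$ therefore contribute $O((PJ)^CX^{3+\epsilon}\eta^\delta)$. Combine this with \eqref{tail}, taking $J$ to be a small power of $1/\eta$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Lemma \ref{Key}]
The sum to be bounded is
\begin{align*}
I=\int_0^1D(\xi)\Phi(g_N(\xi))\,d\xi,\qquad D(\xi)=\sum_{b\ne b'}\beta_b\beta'_{b'}e\big((b^2-b'^2)\xi\big),
\end{align*}
and $\int_0^1|D|\le2X$. We cover the circle by overlapping arcs, as in Jutila's circle method \cite{Jutila}. Let $\Phi$ be invariant under $\Gamma_1(M)$. Fix a nonzero smooth $w\ge0$ supported in $[1,2]$, and put $\rho(x,y)=w(x)w(y/x)$. For $H\ge1$, let $E(g)=\sum\rho((c,d)g/H)$, summed over primitive $(c,d)\equiv(0,1)\pmod M$.

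On the support of $\Phi$ we can write $g=\gamma g_0$ with $\gamma\in\SL(\ZZ)$ and $\|g_0\|\ll P^C$. The vector $(c,d)\gamma$ runs over the primitive vectors in one primitive class modulo $M$. Counting them by M\"obius inversion gives
\begin{align*}
E(g)=E_0H^2+O(P^CH^{3/2}),\qquad E_0=\frac1{M^2}\prod_{p\nmid M}\Big(1-\frac1{p^2}\Big)\int_{\RR^2}\rho.
\end{align*}
Insert $E(g_N(\xi))/(E_0H^2)$ in $I$, and put $Q=HX$ and $\xi=-d/c+t/N$. Each $(c,d)$ is the bottom row of an element of $\Gamma_1(M)$. So by \eqref{bruhat}, up to an error $O(P^CXH^{-1/2})$, the integral $I$ equals
\begin{align*}
\frac1{E_0Q^2}\int w(t)\sum_{M\mid c}w\Big(\frac cQ\Big)\sumstar_{\substack{d\bmod c\\d\equiv1\bmod M}}D\Big(\frac tN-\frac dc\Big)\,\Phi\Big(\nn\Big(\frac{\bar d}c\Big)\sigma\Big(\frac cX\Big)\nn(t)\Big)dt.
\end{align*}

Fix $t\in[1,2]$ and absorb $e(t(b^2-b'^2)/N)$ in $\beta$ and $\beta'$. By partial summation, $\beta$ remains $\eta$-flat after division by a constant. Expand
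\begin{align*}
w(y)\,\Phi\big(\nn(x)\sigma(Hy)\nn(t)\big)=\sum_{m\in\ZZ}W_m(y)e(mx).
\end{align*}
We have $W_0\ll P^C$, uniformly in $H$. Since $b\ne b'$, \eqref{ramanujan} shows that the term $m=0$ contributes $O(P^CX^{2+\epsilon}/Q)$. For $m\ne0$, partial integration gives $\|W_m\|_{(j)}\ll(PH)^{O_{i,j}(1)}|m|^{-i}$ for all fixed $i,j$. Apply Lemma \ref{Kloosterman} with $(PH)^{O(1)}|m|$ in place of $P$, and choose $i$ so that the sum over $m$ converges. We obtain
\begin{align*}
I\ll X^{1+\epsilon}\big(P^CH^{-1/2}+(PH)^C\eta^\delta\big).
\end{align*}
The lemma follows on taking $H$ to be a small power of $1/\eta$.
\end{proof}

\section{Proofs of the theorems}\label{Proofs}
\begin{proof}[Proof of Theorem \ref{thmMain}]
Let $F=F_0-F^\sharp$. This function does not depend on $R$, and $F(m)\ll k^2X^\epsilon$ for $|m|\le N$ by \eqref{Aq}. By \eqref{split} and \eqref{M1},
\begin{align*}
\BB(F)=M_2+O\big(k^6X^{2+\epsilon}(Z^{-\delta}+R^{-\delta})\big)
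\end{align*}
for every $2\le R\le X^{1/2}$. We bound $M_2$ by Lemma \ref{Minor} with $P=kR$. If $\alpha$ or $\beta$ is $\eta$-flat, take $R$ to be twice a small power of $1/\eta$. This gives $\BB(F)\ll k^CX^{2+\epsilon}(\eta^\delta+Z^{-\delta})$. If both are indicators of progressions, take $R$ to be a small power of $X$. This gives $\BB(F)\ll k^CX^{2+\epsilon}Z^{-\delta}$.

Lemma \ref{Dual}, with $\eta_0$ a small power of $1/Z$, now shows that $\BB(F)\ll k^CX^{2+\epsilon}Z^{-\delta}$ for all admissible $\alpha,\beta$. To remove the factor $e^{-2\pi m/N}$, apply this to $\alpha_ae^{-2\pi a^2/N}$ and $\beta_be^{-2\pi b^2/N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCusp}]
For $g$ with bottom row $(c,d)$, let $\phi_0(g)=(ci+d)^{-\ell}f(gi)$. This function is invariant under $\Gamma_1(M)$, has bounded derivatives, and is $O_f(1/\hgt(g))$. The function $F=X\widetilde\phi_0$ vanishes for $m\le0$, and
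\begin{align*}
F(m)=\lambda(m)(m/N)^{(\ell-1)/2}e^{-2\pi m/N}\qquad(m\ge1).
\end{align*}
By the bounds of Deligne and Deligne--Serre, $\lambda(m)\ll_fm^\epsilon$. By \eqref{convex}, replacing $\phi_0$ by $\phi_0\varrho(\hgt/R)$, which has complexity $R$, changes $\BB_{-h}(F)$ by $O_f(N/R)$. As in the previous proof, Lemmas \ref{Minor} and \ref{Dual} give $\BB_{-h}(F)\ll_fN^{1-\delta}$. Arguing in the same way with $\overline{\phi_0}$, we obtain for both signs
\begin{align*}
\sum_{a,b}\alpha_a\beta_bF\big(\pm(a^2+b^2+h)\big)\ll_fN^{1-\delta}.
\end{align*}

Let $w(y)$ be $y^{(1-\ell)/2}e^{2\pi y}$ times a smooth cutoff which is supported in $[\Delta,4]$ and equals $1$ on $[2\Delta,3]$. Replacing $\lambda(m)$ by $F(m)w(m/N)$ costs $O_f(\Delta N^{1+\epsilon})$. Fourier inversion of $w$ separates $a$ and $b$, at the cost of a factor $\|\hat w\|_1\ll\Delta^{-\ell-2}$. Take $\Delta$ to be a small power of $1/N$, depending on $\ell$.
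\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPrimes}]
Put $\LL=\log N$, $\Omega=X/\lceil\LL^{30}\rceil$ and $Z=N^{1/4}$. By the Cauchy--Schwarz inequality and the bound $\sum_{m\le N}\tau(m)^3\ll N\LL^7$, there are $O(N\LL^{-11})$ solutions with $\min(p_1,p_2)\le\Omega$. Let $\varpi(a)=\log a$ if $a>\Omega$ is prime, and $\varpi(a)=0$ otherwise.

Below, $d$ is squarefree and coprime to $6$. Let $S_d$ be the sum of $\varpi(a)\varpi(b)$ over the solutions of \eqref{lagrange} with $x,y\in\ZZ$ and $d\mid xy$. Write $G_d$ for the function $G$ attached to $\kappa=\one_{d\mid xy}$. Theorem \ref{thmMain} gives
\begin{align}\label{Sd}
S_d=\pi\sum_{q\le Z}\ \sumstar_{s\bmod q}G_d(s/q)U(s/q)e(-sN/q)+O(d^CN^{1-\delta}),
\end{align}
where $U(\xi)=\sum_{a^2+b^2<N}\varpi(a)\varpi(b)e((a^2+b^2)\xi)$.

The number $G_d(s/q)$ is a product of local factors. For odd $p$ with $p^j\,\|\,q$ and $j\ge1$, the factor is at most $p^{-j}$ if $p\nmid d$, and at most $3p^{-j}$ if $p\mid d$. For $p\mid d$ and $p\nmid q$, it is at most $2/p$. Using \eqref{gauss} at $p=2$, we obtain
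\begin{align}\label{Gd}
\sum_{d\le N}|G_d(s/q)|\ll\LL^2\tau(q)^2/q.
\end{align}

We claim that
\begin{align}\label{primesBDH}
\sum_{q\le Z}\frac{\tau(q)^2}q\sumstar_{s\bmod q}\Big|U(s/q)-\frac{\pi N}4G^*(s/q)^2\Big|\ll N\LL^{-19}.
\end{align}
Following \cite{Plaksin} and \cite[\S4]{Li}, cut $(0,X]^2$ into squares of side $\Omega$, and divide both $U$ and the area $\pi N/4$ among them. For any numbers $z_u$,
\begin{align}\label{roots}
\frac1q\sum_{s\bmod q}\Big|\sumstar_{u\bmod q}z_ue(su^2/q)\Big|^2\ll\tau(q)\sumstar_{u\bmod q}|z_u|^2.
\end{align}
The primes in the support of $\varpi$ are coprime to $q$. The sum of $\varpi$ over a class modulo $q$ in one side of a square is $O(\LL\Omega/q)$, and so is $\Omega/\varphi(q)$.

There are $O(\LL^{30})$ squares which meet the axes or the circle $a^2+b^2=N$. In these, detect $a^2+b^2<N$ by a Fourier integral, which separates $a$ and $b$ at the cost of a factor $\LL$. By \eqref{roots} and the Cauchy--Schwarz inequality, each contributes $\ll\LL^3\Omega^2\sum_{q\le Z}\tau(q)^3/q\ll\LL^{11}\Omega^2$ to \eqref{primesBDH}, which is acceptable.

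For an interior square, let $v(q)$ be the sum, over both sides $I$ and all reduced $u\bmod q$, of
\begin{align*}
\Big|\sum_{a\in I,\ a\equiv u\bmod q}\varpi(a)-\frac\Omega{\varphi(q)}\Big|^2.
\end{align*}
By \eqref{roots}, the square contributes $\ll\LL\Omega\sum_{q\le Z}\tau(q)^3q^{-1/2}v(q)^{1/2}$. The Barban--Davenport--Halberstam theorem \cite[Chapter 29]{Davenport} gives $\sum_{q\le Z}v(q)\ll_AX^2\LL^{-A}$ for every $A$. The Cauchy--Schwarz inequality now proves \eqref{primesBDH}.

Next we complete the singular series. We have $G^*(s/q)=0$ unless $q$ divides $8$ times an odd squarefree number. For odd $p$, we have $G^*(s/p)=((\frac sp)\mathfrak g_p-1)/(p-1)$, where $\mathfrak g_p$ is the quadratic Gauss sum. Let $\sigma_p$ be $p$ times the probability that
\begin{align*}
u^2+v^2+x^2+y^2\equiv N\pmod p,
\end{align*}
where $u,v$ are random units and $x,y$ are random residues. For $p=2$, use the modulus $8$ and the factor $8$. Define $\sigma_p'$ by adding the condition $p\mid xy$ to this event, and $\sigma_p^*$ by letting all four variables be random units. Then $\mathfrak S(N)=\prod_p\sigma_p^*$ and $\sigma_p-\sigma_p'=(1-1/p)^2\sigma_p^*$. The formula for $G^*$ shows that $\sigma_p$ and $\sigma_p^*$ are $1+O((p,N)/p^2)$. Thus, after $U$ is replaced by $\frac\pi4NG^{*2}$, extending \eqref{Sd} to all $q$ costs $O(d^CN^{1-\delta})$. By \eqref{Gd} and \eqref{primesBDH}, for a small absolute $\vartheta>0$,
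\begin{align*}
\sum_{d\le N^\vartheta}\Big|S_d-\frac{\pi^2N}4\prod_{p\mid d}\sigma_p'\prod_{p\nmid d}\sigma_p\Big|\ll N\LL^{-17}.
\end{align*}

Since $N\equiv4\pmod{24}$, we have $\sigma_2^*,\sigma_3^*>0$ and $\sigma_2'=\sigma_3'=0$, and every solution counted has $(xy,6)=1$. For $p\ge5$, the Cauchy--Davenport theorem gives $\sigma_p^*>0$, and a trivial count gives $\sigma_p'\le4/(p-1)$. So the densities $\sigma_p'/\sigma_p$ are $O(1/p)$ and bounded away from $1$, uniformly in $N$. Also $\mathfrak S(N)\gg\LL^{-1}$. By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, the solutions in which $xy$ has no prime factor below $z$ have total weight
\begin{align*}
\frac{\pi^2N}4\prod_{p<z}\Big(1-\frac1p\Big)^2\sigma_p^*\prod_{p\ge z}\sigma_p\cdot\big(1+O(e^{-\vartheta\log N/\log z})\big)+O(N\LL^{-17}).
\end{align*}
As $z\ge\LL^2$, we have $\prod_{p\ge z}\sigma_p/\sigma_p^*=1+O(1/\LL)$. Each solution has weight $\frac14\LL^2(1+O(\log\LL/\LL))$, and $xy\ne0$. Dividing by this weight and by the four choices of signs of $x,y$ gives the theorem.
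\end{proof}

\begin{thebibliography}{99}
\bibitem{BGLR} V. Blomer, L. Grimmelt, J. Li and S. L. Rydin Myerson, Additive problems with almost prime squares, \emph{Geom. Funct. Anal.} 33 (2023), 1173--1242.
\bibitem{BF} J. Br\"udern and \'E. Fouvry, Lagrange's four squares theorem with almost prime variables, \emph{J. Reine Angew. Math.} 454 (1994), 59--96.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988), 97--110.
\bibitem{Davenport} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.
\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, Representations by the determinant and mean values of $L$-functions, in \emph{Sieve methods, exponential sums, and their applications in number theory}, Cambridge Univ. Press, 1997, 109--115.
\bibitem{Greaves} G. Greaves, On the representation of a number in the form $x^2+y^2+p^2+q^2$ where $p,q$ are odd primes, \emph{Acta Arith.} 29 (1976), 257--274.
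\bibitem{GP} B. Green and S. Peluse, Sums of four squares of primes, arXiv:2612.18845.
\bibitem{GSS} R. Guria, P. Sharma and S. Singh, On quadric surfaces weighted by arbitrary coefficients, arXiv:2610.12944.
\bibitem{HB} D. R. Heath-Brown, The square sieve and consecutive square-free numbers, \emph{Math. Ann.} 266 (1984), 251--259.
\bibitem{HBT} D. R. Heath-Brown and D. I. Tolev, Lagrange's four squares theorem with one prime and three almost-prime variables, \emph{J. Reine Angew. Math.} 558 (2003), 159--224.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Jutila} M. Jutila, A variant of the circle method, in \emph{Sieve methods, exponential sums, and their applications in number theory}, Cambridge Univ. Press, 1997, 245--254.
\bibitem{Kum} V. V. Kumaraswamy, Counting integer points on quadrics with arithmetic weights, \emph{Trans. Amer. Math. Soc.} 373 (2020), 6929--6959.
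\bibitem{Li} J. Li, A binary quadratic Titchmarsh divisor problem, \emph{Acta Arith.} 192 (2020), 341--361.
\bibitem{PP} S. Peluse and S. Prendiville, Quantitative bounds in the nonlinear Roth theorem, \emph{Invent. Math.} 238 (2024), 865--903.
\bibitem{Plaksin} V. A. Plaksin, An asymptotic formula for the number of solutions of a nonlinear equation with prime numbers, \emph{Math. USSR Izv.} 18 (1982), 275--348.
\bibitem{Selberg} A. Selberg, On the estimation of Fourier coefficients of modular forms, \emph{Proc. Sympos. Pure Math.} 8 (1965), 1--15.
\bibitem{Shields} P. Shields, \emph{Some applications of sieve methods in number theory}, thesis, University of Wales, Cardiff, 1979.
\bibitem{Shintani} T. Shintani, On construction of holomorphic cusp forms of half integral weight, \emph{Nagoya Math. J.} 58 (1975), 83--126.
\bibitem{Sun} Y.-C. Sun, Lagrange's four-square theorem with two prime and two almost prime variables, arXiv:2612.17112.
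\bibitem{TZ} K.-M. Tsang and L. Zhao, On Lagrange's four squares theorem with almost prime variables, \emph{J. Reine Angew. Math.} 726 (2017), 129--171.
\bibitem{Venkatesh} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} 172 (2010), 989--1094.
\end{thebibliography}
\end{document}
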